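\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{te}{Theorem}[section]
\newtheorem{prop}[te]{Proposition}
\newtheorem{co}[te]{Corollary}
\newtheorem{lemme}[te]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[te]{Definition}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\Tp}{\mathrm{Tp}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Exponential growth is not preserved under elementary equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct two finitely generated groups with the same first-order theory, one of exponential growth and the other of intermediate growth, at most $\exp(n^{0.86})$. Their common theory has finitely generated models of uncountably many growth types.
\end{abstract}
\maketitle

\section{Introduction}

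The solution of Tarski's problem on free groups drew attention to a general question: how much of the large-scale geometry of a finitely generated group is recorded in its first-order theory? Sometimes a great deal is. For instance, Sela showed that the class of torsion-free hyperbolic groups is closed under elementary equivalence, among finitely generated groups \cite{Sel09}. For word growth, there is the following well-known consequence of Gromov's theorem \cite{Gro81}.

\begin{te}\label{poly}
Let $G$ and $H$ be elementarily equivalent finitely generated groups. If $G$ has polynomial growth, so does $H$.
\end{te}

Indeed, $G$ is virtually nilpotent, so it is linear and satisfies a law $[x_1^e,\ldots,x_c^e]=1$. Both properties pass to $H$, which embeds into an ultrapower of $G$. By the Tits alternative $H$ is virtually solvable, and the law then forces it to be virtually nilpotent.

Recall that the growth function of a finitely generated group counts the elements of word length at most $n$. The growth is exponential if this function is bounded below by $c^n$ for some $c>1$, and intermediate if it is neither exponential nor polynomial. Groups of intermediate growth were discovered by Grigorchuk \cite{Gri84}. Theorem \ref{poly} says that first-order logic recognizes one of these three classes, and one may ask whether it tells the other two apart. To our knowledge, this question was open. We show that the answer is no.

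\begin{te}\label{main}
There exist two elementarily equivalent finitely generated groups $G$ and $H$ such that $G$ has intermediate growth and $H$ has exponential growth.
\end{te}

More precisely, the growth function of $G$ is dominated by $\exp(n^{0.86})$, and $G$ is a quotient of $H$. Moreover, no subexponential function bounds the growth of all the models of intermediate growth.

\begin{te}\label{cofinal}
Let $G$ be the group of Theorem \ref{main}, and let $f$ be a non-decreasing function of subexponential growth. There is a finitely generated group of intermediate growth which is elementarily equivalent to $G$ and whose growth function is not dominated by $f$. The finitely generated models of the theory of $G$ have uncountably many growth types.
\end{te}

\subsection*{Some remarks}
Linearity and solvability are preserved under elementary equivalence, and neither is compatible with intermediate growth. So Theorem \ref{main} has no analogue for linear or solvable groups.

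Large families of elementarily equivalent finitely generated groups were known before. The closest earlier work is Osin's topological zero-one law \cite{Osi21}: if a closed, isomorphism-invariant set of marked groups contains a dense isomorphism class, then its generic members are elementarily equivalent. Combined with a construction of Nekrashevych \cite{Nek07}, this gives continuum many elementarily equivalent groups of intermediate growth. Kharlampovich, Miasnikov and Osin \cite{KMO26} found continuum many elementarily equivalent central extensions of $\mathbb{Z}^2\wr\mathbb{Z}$. However, exponential growth itself obeys the zero-one law, so two generic groups of such a family always fall on the same side of the dichotomy.

Our groups depend on a compact set given by Lusin's theorem. We make no claim about their presentations or their word problem.

\subsection*{Strategy of proof}
We construct a finitely generated group $\Gamma$ and a family of quotients $\Gamma_\omega$, where $\omega$ is a random sequence of digits. For a compact set $K$ of sequences, let $\Gamma_K$ be the image of $\Gamma$ in $\prod_{\omega\in K}\Gamma_\omega$. The proof rests on a contrast between two features of $\Gamma_K$.

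On the one hand, the growth of $\Gamma_K$ depends on the size of $K$. Each $\Gamma_\omega$ has intermediate growth, and so does $\Gamma_K$ when $K$ is thin. When $K$ has positive measure, there are words of length $n$ from which the various quotients read a linear number of independent bits. Then $\Gamma_K$ has exponential growth.

On the other hand, the theory of $\Gamma_K$ does not depend on the size of $K$. Elements of $\Gamma$ can be glued along clopen subsets of $K$, so $\Gamma_K$ is a Boolean product of the groups $\Gamma_\omega$. Almost all of these groups are elementarily equivalent, by Kolmogorov's zero-one law, and by Lusin's theorem their first-order properties vary continuously on a compact set of positive measure. Inside this set, all Cantor subsets give the same theory.

Several ingredients are borrowed. The comparison of Boolean products is a special case of the theorem of Feferman and Vaught \cite{FV59}, in the form given to it by Comer \cite{Com74} and by Burris and Werner \cite{BW79}. Our use of a zero-one law is a measurable variant of Osin's. The mechanism that slows down the groups $\Gamma_\omega$ is that of Nekrashevych's simple groups of intermediate growth \cite{Nek18}. We estimate it by counting traverses, following Bartholdi, Nekrashevych and Zheng \cite{BNZ22}. The way we generate large alternating groups is modelled on arguments for topological full groups \cite{Mat06,Nek19}. We include proofs of the versions that we need.

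\section{Preliminaries}

\subsection{Types of finite rank}
Let $S$ be a group and $\bar g=(g_1,\ldots,g_p)$ a tuple of elements of $S$, possibly empty. Let $\tp_0(S,\bar g)$ be the list of all relations $g_i=g_j$ and $g_ig_j=g_l$ that hold in $S$, and set
\[\tp_{r+1}(S,\bar g)=\lbrace \tp_r(S,\bar gh) \mid h\in S\rbrace .\]
For fixed $p$ and $r$, there are finitely many possible values of $\tp_r$. By Fra\"iss\'e's theorem \cite[Section 3.3]{Hod93}, two groups $S$ and $S'$ are elementarily equivalent if and only if $\tp_r(S,\varnothing)=\tp_r(S',\varnothing)$ for every $r$. We then write $S\equiv S'$.

\subsection{Growth}
A function $f$ is \emph{dominated} by $g$ if there is an integer $C$ such that $f(n)\leq Cg(Cn)$ for all $n\geq 1$. The growth type of a finitely generated group is the class of its growth function $\gamma$ up to mutual domination. It does not depend on the generating set, and it is shared by finite-index subgroups. Since $\gamma$ is submultiplicative, $\frac1n\log\gamma(n)$ converges to its infimum. The growth is exponential if this limit is positive, and subexponential otherwise.

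\subsection{Sequences of digits}
Let $D=\lbrace 0,\ldots,11\rbrace$, and let $X$ be the space of sequences $\omega=(\omega_1,\omega_2,\ldots)$ in $D$, with the uniform product measure $\nu$. For $\alpha\in D^k$, we denote by $[\alpha]$ the set of sequences that begin with $\alpha$. For $K\subset X$, let $p_K(k)$ be the number of $\alpha\in D^k$ such that $[\alpha]$ meets $K$. If $K$ is compact, then
\begin{equation}\label{prefixes}
p_K(k)\geq \nu(K)\,12^k .
\end{equation}
A \emph{Cantor subset} of $X$ is a non-empty compact subset without isolated points.

\begin{lemme}\label{thin}
Every Cantor subset $K$ of $X$ contains a Cantor subset $K'$ such that $p_{K'}(k)\leq k+1$ for all $k$.
\end{lemme}

\begin{proof}
The prefixes of the elements of $K$ form a tree in which every vertex has a descendant with at least two children. We build a subtree level by level, keeping its current branches in a queue. Each branch is prolonged by one child at each level, with one exception. The branch at the head of the queue is steered towards a vertex with at least two children, and there it splits in two. The two new branches go to the back of the queue. At most one branch splits at each level, and every branch eventually splits. Take for $K'$ the set of infinite paths of this subtree.
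\end{proof}

\section{How to compare diagonal products using first-order logic}

In this section, $\Gamma$ is a countable group, $\Omega$ is a subset of $X$, and $(\Gamma_\omega)_{\omega\in\Omega}$ is a family of quotients of $\Gamma$. The image of $g\in\Gamma$ in $\Gamma_\omega$ is denoted by $g(\omega)$. For $K\subset\Omega$, the \emph{diagonal product} $\Gamma_K$ is the image of $\Gamma$ in $\prod_{\omega\in K}\Gamma_\omega$.

\subsection{Gluing and continuity}

\begin{de}
The family has the \emph{gluing property} if, for every $g\in\Gamma$ and every $\alpha\in\bigcup_kD^k$, there is $g'\in\Gamma$ such that $g'(\omega)=g(\omega)$ for $\omega\in\Omega\cap[\alpha]$ and $g'(\omega)=1$ for $\omega\in\Omega\setminus[\alpha]$.

The family is \emph{elementarily continuous} on $K\subset\Omega$ if, for every $r$ and every finite tuple $\bar g$ in $\Gamma$, the map $\omega\mapsto\tp_r(\Gamma_\omega,\bar g(\omega))$ is locally constant on $K$.
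\end{de}

Suppose that the gluing property holds and that $K\subset\Omega$ is compact. A finite partition of $K$ into relatively clopen sets $U_i$ is determined by the prefixes of some fixed length. Hence, given elements $g_i\in\Gamma$, there is $g\in\Gamma$ that agrees with $g_i$ on $U_i$ for each $i$.

\begin{prop}\label{FV}
Suppose that the family has the gluing property and is elementarily continuous on $K$, and that the groups $\Gamma_\omega$, $\omega\in K$, are pairwise elementarily equivalent. If $K_1$ and $K_2$ are Cantor subsets of $K$, then $\Gamma_{K_1}\equiv\Gamma_{K_2}$.
\end{prop}

\begin{proof}
For a tuple $\bar g$ in $\Gamma$, consider the finite set
\[\Tp_r(K_i,\bar g)=\lbrace\tp_r(\Gamma_\omega,\bar g(\omega))\mid\omega\in K_i\rbrace .\]
We prove by induction on $r$ that, for all tuples $\bar g,\bar g'$ of the same length,
\[\Tp_r(K_1,\bar g)=\Tp_r(K_2,\bar g')\ \Longrightarrow\ \tp_r(\Gamma_{K_1},\bar g)=\tp_r(\Gamma_{K_2},\bar g').\]
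The proposition follows by taking empty tuples.

The case $r=0$ is clear, because an equation holds in $\Gamma_{K_i}$ if and only if it holds in $\Gamma_\omega$ for every $\omega\in K_i$.

Assume that $\Tp_{r+1}(K_1,\bar g)=\Tp_{r+1}(K_2,\bar g')$, and let $h\in\Gamma$. By symmetry and by the induction hypothesis, it suffices to find $h'\in\Gamma$ such that
\begin{equation}\label{forth}
\Tp_r(K_1,\bar gh)=\Tp_r(K_2,\bar g'h').
\end{equation}
Let $\theta\in\Tp_{r+1}(K_1,\bar g)$. Let $U_\theta\subset K_1$ and $U'_\theta\subset K_2$ be the sets on which $\bar g$, respectively $\bar g'$, has type $\theta$. They are non-empty and clopen. Let $\eta_1,\ldots,\eta_s$ be the values of $\tp_r(\Gamma_\omega,\bar g(\omega)h(\omega))$ for $\omega\in U_\theta$. By definition, they are elements of $\theta$. Since $K_2$ has no isolated points, we can split $U'_\theta$ into $s$ non-empty clopen sets $U'_{\theta,1},\ldots,U'_{\theta,s}$.

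Let $\omega\in U'_{\theta,i}$. As $\eta_i\in\theta$, there is $x\in\Gamma$ such that $\tp_r(\Gamma_\omega,\bar g'(\omega)x(\omega))=\eta_i$. By elementary continuity, the same $x$ works on a neighbourhood of $\omega$ in $U'_{\theta,i}$. By compactness and gluing, there is a single $h'\in\Gamma$ such that $\bar g'h'$ has type $\eta_i$ at every point of $U'_{\theta,i}$, for all $\theta$ and all $i$. This element satisfies \eqref{forth}.
\end{proof}

\subsection{A large set of continuity}
Two sequences are \emph{tail equivalent} if they differ in finitely many coordinates.

\begin{prop}\label{Lusin}
Suppose that:
\begin{itemize}
\item $\Omega$ is a Borel set of full measure, invariant under tail equivalence;
\item the set $\lbrace\omega\in\Omega\mid g(\omega)=1\rbrace$ is Borel for every $g\in\Gamma$;
\item $\Gamma_\omega\simeq\Gamma_{\omega'}$ whenever $\omega$ and $\omega'$ are tail equivalent.
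\end{itemize}
Then there is a Cantor set $K\subset\Omega$ with the following properties.
\begin{itemize}
\item Every non-empty relatively open subset of $K$ has positive measure.
\item The family is elementarily continuous on $K$.
\item The groups $\Gamma_\omega$, $\omega\in K$, are pairwise elementarily equivalent.
\end{itemize}
\end{prop}

\begin{proof}
The maps $\omega\mapsto\tp_r(\Gamma_\omega,\bar g(\omega))$ are Borel. This holds for $r=0$ by assumption, and it follows for all $r$ by induction, because $\Gamma$ is countable. When $\bar g$ is empty, these maps are invariant under tail equivalence, so they are almost everywhere constant by Kolmogorov's zero-one law. Hence there is a Borel set $\Omega_0\subset\Omega$ of full measure on which all the groups $\Gamma_\omega$ are elementarily equivalent.

There are countably many pairs $(r,\bar g)$. By Lusin's theorem \cite[Theorem 17.12]{Kec95}, there is a compact subset of $\Omega_0$ of positive measure on which all the corresponding maps are continuous. Let $K$ be the support of the restriction of $\nu$ to this compact set. It has no isolated points, since $\nu$ has no atoms.
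\end{proof}

\section{Coloured chains}

We now build a family of groups to which the previous section applies. Permutations act on the right.

\subsection{Definitions}
Let $V=(\mathbb{Z}/2\mathbb{Z})^2$, and let $\chi_0,\chi_1,\chi_2:V\to\mathbb{Z}/2\mathbb{Z}$ be its three non-zero homomorphisms, which we call \emph{characters}. Note that each non-zero $v\in V$ satisfies $\chi_c(v)=1$ for exactly two indices $c$.

We define finite sets $B_k$. Each has two disjoint subsets $L$ and $R$, called its \emph{ends}, and each end is identified with the set of \emph{floors} $\lbrace1,2,3,4\rbrace$. The set $B_0$ consists of its two ends and two further points. The set $B_{k+1}=B_k\times D$ consists of twelve copies of $B_k$, its \emph{sub-blocks}, numbered from $0$ to $11$. We link consecutive sub-blocks by \emph{junctions}, each labelled by a character.
\begin{itemize}
\item For $0\leq q\leq 5$, a junction links the ends $R$ of the sub-blocks $2q$ and $2q+1$. Its character is $\chi_{q\bmod 3}$. These two sub-blocks form the \emph{pair} number $q$.
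\item For $1\leq q\leq 5$, a junction links the ends $L$ of the sub-blocks $2q-1$ and $2q$. Its character is $\chi_0$.
\end{itemize}
The ends $L$ and $R$ of $B_{k+1}$ are the ends $L$ of the sub-blocks $0$ and $11$ respectively. The sub-blocks keep their own inner junctions. Thus $B_k$ is a chain of $12^k$ copies of $B_0$, called \emph{cells}.

Identify $B_k$ with the sub-block number $1$ of $B_{k+1}$, and let $Y=\bigcup_kB_k$. For every $k$, the set $Y$ is partitioned into copies of $B_k$, the \emph{blocks of level $k$}, which form a bi-infinite chain. Let $\cZ_k$ be the set of these blocks. A junction between two consecutive blocks of level $k$ links $L$ to $L$ or $R$ to $R$. The group $V$ acts on $Y$ as follows. At a junction with character $\chi$, the element $v$ exchanges the two linked ends, floor by floor, if $\chi(v)=1$. It fixes all other points.

Next, we colour the blocks with the set $T=\lbrace0,\ldots,13\rbrace$. For $j\in D$ and $\tau\in T$, let $u(j,\tau)$ be the following word of length $12$ over $T$, whose positions are read modulo $12$:
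\begin{itemize}
\item the letter at position $j-1$ is the integer $j+2$;
\item the letters at positions $j,j+1,j+2,j+3$ are the four binary digits of $\tau$, the least significant one being at position $j$;
\item all other letters are $0$.
\end{itemize}
We shall use three properties of these words.
\begin{itemize}
\item[(U1)] The only letter of $u(j,\tau)$ greater than $1$ is $j+2$, at position $j-1$. For fixed $j$, the words $u(j,\tau)$ are pairwise distinct.
\item[(U2)] The words $u(j,0)$ and $u(j,1)$ differ only at position $j$, where their letters are $0$ and $1$ respectively.
\item[(U3)] For each $c\in\lbrace0,1,2\rbrace$, there is a pair with character $\chi_c$ at both positions of which $u(j,\tau)$ has the letter $0$.
\end{itemize}
For (U3), observe that the five positions $j-1,\ldots,j+3$ meet three cyclically consecutive pairs. The other three pairs are cyclically consecutive too, so their characters are distinct.

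Let $\Omega$ be the set of $\omega\in X$ in which the digit $6$ occurs infinitely often. It is a Borel set of full measure, invariant under tail equivalence. For $\omega\in\Omega$, there is a unique colouring of the blocks of all levels that obeys the following rule:
\begin{quote}
if a block of level $k+1$ has colour $\tau$, then the colours of its twelve sub-blocks spell the word $u(\omega_{k+1},\tau)$.
\end{quote}
Indeed, the letter at position $1$ of $u(6,\tau)$ is $0$ for every $\tau$. So whenever $\omega_{m+1}=6$, the block $B_m\subset Y$ must have colour $0$. This determines the colours of all the blocks contained in $B_m$, consistently as $m$ increases. The following facts are immediate from this description.
\begin{itemize}
\item The colour of a given block of level $k$ is a locally constant function on $\Omega$, and it depends only on the digits $\omega_i$ with $i>k$.
\item The colours of the cells of a block of level $k$ depend only on the colour $\tau$ of this block and on $\alpha=(\omega_1,\ldots,\omega_k)$. We denote by $B_k[\alpha,\tau]$ the set $B_k$ with this colouring of its cells.
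\item At each level, the colours $0$ and $1$ both occur. Indeed, $0$ and some non-zero colour occur at every level, and $u(j,\tau)$ contains the letter $1$ if $\tau\neq0$.
\end{itemize}

\begin{de}
Let $A=\Alt(B_0)^T$. An element $(a_\tau)_{\tau\in T}$ of $A$ acts on $\Omega\times Y$ by applying $a_\tau$ to each cell of $\lbrace\omega\rbrace\times Y$ that has colour $\tau$ for $\omega$. The group $V$ acts on $\Omega\times Y$ through $Y$. We set
\[\Delta=\langle A,V\rangle,\qquad \Gamma=\langle vAv\mid v\in V\rangle .\]
The groups $\Delta_\omega$ and $\Gamma_\omega$ are their images in $\Sym(\lbrace\omega\rbrace\times Y)=\Sym(Y)$.
\end{de}

The group $\Gamma$ is finitely generated and normal in $\Delta$, of index at most $4$. Hence, for every non-empty $K\subset\Omega$, the diagonal products $\Gamma_K$ and $\Delta_K$ have the same growth type. We denote by $\gamma_K$ the growth function of $\Delta_K$ with respect to $A\cup V$.

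\subsection{The family has the gluing property}
For $P\subset\Omega\times\cZ_k$ and $g\in\Sym(B_k)$, let $g_P$ be the permutation of $\Omega\times Y$ that acts as $g$ on $\lbrace\omega\rbrace\times Z$ for each $(\omega,Z)\in P$, and trivially elsewhere. We say that $P$ is \emph{good} if $g_P\in\Gamma$ for every $g\in\Alt(B_k)$.

\begin{prop}\label{good}
For all $k\geq0$, $\alpha\in D^k$ and $\tau\in T$, the set
\[P(\alpha,\tau)=\lbrace(\omega,Z)\in\Omega\times\cZ_k\mid\omega\in[\alpha]\text{ and $Z$ has colour $\tau$ for $\omega$}\rbrace\]
is good.
\end{prop}

\begin{proof}
For $k=0$, this is the definition of $A$. Assume that the statement holds at level $k$. Then $\Omega\times\cZ_k$ is good, being a finite disjoint union of good sets.

\medskip
\textbf{Step 1: good sets at level $k$.} The complement of a good set is good. So is the intersection of two good sets, because $[g_P,h_{P'}]=[g,h]_{P\cap P'}$ and $\Alt(B_k)$ is perfect. Thus good sets form a Boolean algebra. Moreover, if $g_P\in\Gamma$ for a single $3$-cycle $g$, then $P$ is good: conjugate $g_P$ by the elements $h_{\Omega\times\cZ_k}$, with $h\in\Alt(B_k)$.

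Write $v\in V$ as $v=v^{\mathrm{in}}v^{\mathrm{out}}$, where $v^{\mathrm{in}}$ acts at the junctions inside blocks of level $k$ and $v^{\mathrm{out}}$ acts at the junctions between them. The permutation $v^{\mathrm{in}}$ is the same on all blocks, and it is even since there are four floors. So $v^{\mathrm{in}}\in\Gamma$, and $v^{\mathrm{out}}$ normalizes $\Gamma$.

\medskip
\textbf{Step 2: moving along a block of level $k+1$.} Let $Z^{(i)}$ denote the sub-block number $i$ of $Z\in\cZ_{k+1}$. For $Q\subset\Omega\times\cZ_{k+1}$, let
\[Q^{(i)}=\lbrace(\omega,Z^{(i)})\mid(\omega,Z)\in Q\rbrace .\]
Fix $0\leq i\leq10$. Let $E\in\lbrace L,R\rbrace$ be the end by which the sub-blocks $i$ and $i+1$ are linked, and choose $v\in V$ on which the character of this junction takes the value $1$. If $g$ is a $3$-cycle supported on $E$, then $v^{\mathrm{out}}$ conjugates $g_{Q^{(i)}}$ to $g_{Q^{(i+1)}}$. By Step 1, $Q^{(i)}$ is good if and only if $Q^{(i+1)}$ is good. Call $Q$ \emph{admissible} if one, and hence each, of the sets $Q^{(i)}$ is good.

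We claim that an admissible set $Q$ is good. The group of all $h\in\Alt(B_{k+1})$ such that $h_Q\in\Gamma$ contains the alternating group of each sub-block. With $i$, $E$ and $v$ as above, let $g$ be a $3$-cycle of $B_k$ that moves one point of $E$ and two points outside $L\cup R$. Then $v^{\mathrm{out}}$ conjugates $g_{Q^{(i)}}$ to $h_Q$, where $h$ is a $3$-cycle that moves two points of the sub-block $i$ and one point of the sub-block $i+1$. A set of $3$-cycles whose supports form a connected cover of a finite set generates its alternating group. This proves the claim.

\medskip
\textbf{Step 3: recognizing the next digit.} For $j\in D$, let $Q_j$ be the set of all $(\omega,Z)\in\Omega\times\cZ_{k+1}$ with $\omega_{k+1}=j$. By (U1), $Q_j^{(j-1)}$ is the set of all $(\omega,Z)\in\Omega\times\cZ_k$ such that $Z$ has colour $j+2$, the index $j-1$ being read modulo $12$. This set is good, so $Q_j$ is admissible. It follows that $\Omega\times\cZ_{k+1}$ is admissible, and that admissible sets form a Boolean algebra.

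If $P\subset\Omega\times\cZ_k$ is good, then $Q=\lbrace(\omega,Z)\mid(\omega,Z^{(i)})\in P\rbrace$ is admissible, because $Q^{(i)}=P\cap(\Omega\times\cZ_{k+1})^{(i)}$. By (U1), the set $P(\alpha j,\tau)$ is the intersection of $Q_j$ with the twelve sets
\[\lbrace(\omega,Z)\mid(\omega,Z^{(i)})\in P(\alpha,u_i)\rbrace,\qquad i\in D,\]
where $u_i$ is the letter at position $i$ of $u(j,\tau)$. So $P(\alpha j,\tau)$ is admissible, hence good.
\end{proof}

\begin{co}\label{family}
The family $(\Gamma_\omega)_{\omega\in\Omega}$ has the gluing property and satisfies the hypotheses of Proposition \ref{Lusin}. Moreover, if $K\subset\Omega$ is non-empty, then $\Gamma_K$ does not have polynomial growth.
\end{co}

\begin{proof}
Let $a\in A$ and $\alpha\in D^k$. For $\omega\in\Omega\cap[\alpha]$, the element $a$ acts on each block of level $k$ and colour $\tau$ by an even permutation $a^{\alpha,\tau}$ of $B_k$, which depends only on $a$, $\alpha$ and $\tau$. By Proposition \ref{good}, the element
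\[a'=\prod_{\tau\in T}(a^{\alpha,\tau})_{P(\alpha,\tau)}\]
belongs to $\Gamma$. It agrees with $a$ over $[\alpha]$ and is trivial elsewhere. The element $va'v$ plays the same role for $vav$. Restriction to $[\alpha]$ is a homomorphism, so the gluing property holds for all elements of $\Gamma$.

Suppose that $\omega_i=\omega'_i$ for all $i>k$. Then $\omega$ and $\omega'$ give the same colours to the blocks of level $k$. Each $a(\omega')$, with $a\in A$, acts on these blocks by even permutations that depend only on their colour. So $a(\omega')\in\Gamma_\omega$ by Proposition \ref{good}. Since $V$ normalizes $\Gamma_\omega$, we get $\Gamma_{\omega'}\subset\Gamma_\omega$. By symmetry, these two subgroups of $\Sym(Y)$ are equal.

For $g\in\Gamma$ and $y\in Y$, the map $\omega\mapsto y\cdot g(\omega)$ is locally constant on $\Omega$. So the set $\lbrace\omega\mid g(\omega)=1\rbrace$ is closed in $\Omega$, hence Borel.

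Finally, $\Gamma_K$ contains a copy of $\Alt(B_k)$ for every $k$. It is therefore not virtually nilpotent, and Gromov's theorem shows that its growth is not polynomial.
\end{proof}

\subsection{Large diagonal products have exponential growth}

\begin{prop}\label{lower}
For every non-empty $K\subset\Omega$ and every $k$, we have $\gamma_K(3\cdot12^k)\geq2^{p_K(k)}$. In particular, if $K$ is compact and $\nu(K)>0$, then $\Gamma_K$ has exponential growth.
\end{prop}

\begin{proof}
Let $\sigma\in A$ exchange the two ends of every cell, floor by floor. Let $\varphi\in A$ exchange the floors $1$ and $2$ in both ends of every cell of colour $1$, and fix all other points. Set $\ell=12^k$, and number the cells of $B_k$ as $c_1,\ldots,c_\ell$, from $L$ to $R$. For $i<\ell$, choose $v_i\in V$ on which the character of the junction between $c_i$ and $c_{i+1}$ takes the value $1$, and let $v_\ell$ be the identity. For $\varepsilon\in\lbrace0,1\rbrace^\ell$, consider the word
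\[w_\varepsilon=(\varphi^{\varepsilon_1}\sigma v_1)(\varphi^{\varepsilon_2}\sigma v_2)\cdots(\varphi^{\varepsilon_\ell}\sigma v_\ell),\]
of length at most $3\ell$.

Fix $\omega\in K$, let $\alpha=(\omega_1,\ldots,\omega_k)$, and let $Z$ be a block of level $k$. Under $w_\varepsilon$, the point on floor $1$ of the end $L$ of $Z$ travels through $c_1,\ldots,c_\ell$ and reaches the end $R$ of $Z$. It arrives on floor $1$ or $2$, according to the parity of the number of indices $i$ such that $\varepsilon_i=1$ and $c_i$ has colour $1$.

By (U2) and induction on $k$, the colourings $B_k[\alpha,0]$ and $B_k[\alpha,1]$ differ at exactly one cell $c_{i(\alpha)}$, which has colour $0$ in the first and $1$ in the second. This cell is obtained by taking the sub-block $\omega_k$ of $B_k$, then its sub-block $\omega_{k-1}$, and so on. In particular, $\alpha\mapsto i(\alpha)$ is injective. Comparing the arrival floors in a block of colour $0$ and in a block of colour $1$, we see that the image of $w_\varepsilon$ in $\Delta_\omega$ determines $\varepsilon_{i(\alpha)}$.

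Hence the image of $w_\varepsilon$ in $\Delta_K$ determines $p_K(k)$ coordinates of $\varepsilon$. This gives the inequality, and the last assertion follows from \eqref{prefixes}.
\end{proof}

\section{Proofs of the theorems}

In this section we deduce the main results from the following upper bound, which is proved in Section \ref{traverses}. Set
\[\beta=\frac{\log12}{\log18}=0.8597\ldots\]

\begin{prop}\label{upper}
There is a constant $C$ such that, for every non-empty $K\subset\Omega$ and every $n\geq2$,
\[\log\gamma_K(n)\leq C\,p_K\big(\lfloor\log_{18}n\rfloor\big)\,n^\beta\log n .\]
\end{prop}

By Corollary \ref{family}, Proposition \ref{Lusin} applies to the family $(\Gamma_\omega)$. From now on in this section, $K\subset\Omega$ denotes the Cantor set that it provides. By Proposition \ref{FV},
\begin{equation}\label{equiv}
\Gamma_{K'}\equiv\Gamma_K\quad\text{for every Cantor subset $K'$ of $K$.}
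\end{equation}

\subsection{Exponential growth is not a first-order invariant}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K'\subset K$ be a Cantor set such that $p_{K'}(k)\leq k+1$ for all $k$ (Lemma \ref{thin}). Set $H=\Gamma_K$ and $G=\Gamma_{K'}$. These groups are finitely generated, $G$ is a quotient of $H$, and $G\equiv H$ by \eqref{equiv}.

Since $\nu(K)>0$, the group $H$ has exponential growth by Proposition \ref{lower}. By Proposition \ref{upper},
\[\log\gamma_{K'}(n)=O\big(n^\beta(\log n)^2\big),\]
so the growth function of $G$ is dominated by $\exp(n^{0.86})$. This growth is not polynomial, by Corollary \ref{family}.
\end{proof}

\subsection{Uncountably many growth types}

\begin{proof}[Proof of Theorem \ref{cofinal}]
Let $\mathcal{K}$ be the space of non-empty compact subsets of $K$, with the Hausdorff topology. It is compact and metrizable. A basis of its topology consists of the sets
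\[\mathcal{U}(F,k)=\lbrace K'\in\mathcal{K}\mid\text{$K'$ and $F$ have the same prefixes of length $k$}\rbrace,\]
where $F\in\mathcal{K}$ and $k\geq0$. Since $K$ has no isolated points, the Cantor subsets of $K$ form a comeagre subset of $\mathcal{K}$ \cite[8.8]{Kec95}.

Fix a finite generating set of $\Gamma$, and let $b_{K'}$ be the corresponding growth function of $\Gamma_{K'}$. For each $g\in\Gamma$, the set $\lbrace\omega\in K\mid g(\omega)=1\rbrace$ is clopen in $K$, by elementary continuity. So, for fixed $n$, the map $K'\mapsto b_{K'}(n)$ is locally constant on $\mathcal{K}$. For each integer $m\geq1$, the following sets are therefore open:
\begin{align*}
\mathcal{S}_m&=\lbrace K'\mid b_{K'}(n)<e^{n/m}\text{ for some }n\geq1\rbrace,\\
\mathcal{F}_m&=\lbrace K'\mid b_{K'}(n)>mf(mn)\text{ for some }n\geq1\rbrace .
\end{align*}
They are also dense. Indeed, each $\mathcal{U}(F,k)$ contains a finite set, which lies in $\mathcal{S}_m$ by Proposition \ref{upper}. It also contains a relatively clopen subset of $K$, which has positive measure and so lies in $\mathcal{F}_m$ by Proposition \ref{lower}.

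By the Baire category theorem, some Cantor set $K'\subset K$ belongs to all the sets $\mathcal{S}_m$ and $\mathcal{F}_m$. The growth of $\Gamma_{K'}$ is subexponential and is not dominated by $f$. It is not polynomial by Corollary \ref{family}, and $\Gamma_{K'}\equiv G$ by \eqref{equiv}.

The same argument handles countably many functions $f$ at once. So no countable list contains the growth types of all the models of intermediate growth.
\end{proof}

\section{From traverses to an upper bound on growth}\label{traverses}

It remains to prove Proposition \ref{upper}. Throughout this section, $w=s_1\cdots s_n$ is a word over the alphabet $A\sqcup V$. We apply its letters one at a time, so that a point at $y$ at time $t$ is at $y\cdot s_{t+1}$ at time $t+1$.

\subsection{Traverses are rare}
The letters act on each coloured set $B_k[\alpha,\tau]$ taken on its own. The elements of $A$ act on the cells according to their colours. The elements of $V$ act at the inner junctions, and fix the two ends of $B_k$ pointwise.

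\begin{de}
A \emph{traverse} of $B_k[\alpha,\tau]$ is a pair $(b,t)$, with $b\in L\cup R$ and $0\leq t<n$, such that the following holds. The point at $b$ at time $t$ is in $L\cup R$ at some later time $t'\leq n$, and at the first such time it is in the end opposite to $b$. Its position and time $(b',t')$ at that moment form the \emph{arrival} of the traverse.
\end{de}

\begin{lemme}\label{rare}
The number $N(\alpha,\tau)$ of traverses of $B_k[\alpha,\tau]$ is at most $8(2/3)^kn$.
\end{lemme}

\begin{proof}
For $k=0$, there are only $8n$ pairs $(b,t)$. It suffices to prove that, for all $\alpha\in D^k$, $j\in D$ and $\tau\in T$,
\[N(\alpha j,\tau)\leq\tfrac23\,N(\alpha,0).\]

Call \emph{excursion} a piece of trajectory in $B_k[\alpha,0]$, over a time interval $[t_1,t_2]$ with $t_1<t_2$, that lies in $L$ at the times $t_1$ and $t_2$ and at no time in between. Its \emph{holonomy} is the sum of the letters of $V$ that are applied to the point, during this interval, while it is in $R$. Let $M$ be the number of excursions with non-zero holonomy. Such an excursion visits $R$, so it begins with a traverse from $L$ to $R$ and finishes with a traverse from $R$ to $L$. Letters act by permutations, so a traverse lies in at most one excursion. Hence
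\begin{equation}\label{exc}
2M\leq N(\alpha,0).
\end{equation}

Fix $c\in\lbrace0,1,2\rbrace$. By (U3), $B_{k+1}[\alpha j,\tau]$ contains a pair $\Pi$ made of two copies of $B_k[\alpha,0]$, whose ends $R$ are linked by a junction with character $\chi_c$. Call their ends $L$ the outer ends of $\Pi$. During a traverse of $B_{k+1}[\alpha j,\tau]$, the point has to cross $\Pi$. So there are times $t_1<t_2$ during the traverse at which it lies in the two different outer ends, and between which it stays in $\Pi$ and avoids the outer ends.

Forget which of the two sub-blocks contains the point. Its motion over $[t_1,t_2]$ then becomes an excursion. The point changes sub-block exactly when it is in $R$ and a letter $v$ with $\chi_c(v)=1$ is applied. It does so an odd number of times, so $\chi_c$ takes the value $1$ on the holonomy.

This excursion, together with the sub-block where it starts, determines the position of the point in $B_{k+1}$ at time $t_1$. That position determines the traverse: go back to the last time $t\leq t_1$ at which the point was in an end of $B_{k+1}$. Therefore $N(\alpha j,\tau)\leq2M_c$, where $M_c$ is the number of excursions on whose holonomy $\chi_c$ takes the value $1$.

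Since $M_0+M_1+M_2=2M$, summing over $c$ gives $3N(\alpha j,\tau)\leq4M$. We conclude with \eqref{exc}.
\end{proof}

\subsection{Recovering an element from its traverses}

\begin{proof}[Proof of Proposition \ref{upper}]
Fix $k\geq0$ and $\alpha\in D^k$. We attach to $w$ a short summary that determines its action on $\lbrace\omega\rbrace\times Y$ for every $\omega\in\Omega\cap[\alpha]$. Below, $C_1,C_2,\ldots$ are absolute constants.

\medskip
\textbf{Step 1: definition of the summary.} A \emph{state} is a triple $(\tau,b,t)\in T\times B_k\times\lbrace0,\ldots,n\rbrace$. It describes a point that is at position $b$, in a block of level $k$ and colour $\tau$, at time $t$. The state is a \emph{departure} if $(b,t)$ is a traverse of $B_k[\alpha,\tau]$, and an \emph{arrival} if $(b,t)$ is the arrival of such a traverse. It is \emph{initial} if it is an arrival or if $t=0$. It is \emph{terminal} if it is a departure or if $t=n$.

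An \emph{environment} consists of three colours and two characters. It describes a chain of three coloured copies of $B_k$: a central block, a neighbour linked to it along $L$, and a neighbour linked to it along $R$. The letters act on this chain, with $V$ fixing its two free ends. Given an environment and an initial state $(\tau,b,t)$, where $\tau$ is the central colour, place a point at $b$ in the central block at time $t$. Follow it until the first time $t'\geq t$ at which its state is terminal. The \emph{outcome} is this terminal state, together with the one of the three blocks in which it is reached.

The \emph{summary} of $w$ is the set of the following records:
\begin{itemize}
\item each departure, together with the corresponding arrival;
\item each environment and each initial state with the central colour, together with the corresponding outcome.
\end{itemize}
It depends only on $w$, $k$ and $\alpha$.

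\medskip
\textbf{Step 2: the summary determines the action.} Let $\omega\in\Omega\cap[\alpha]$, and follow a point of $\lbrace\omega\rbrace\times Y$. Its state at time $0$ is initial.

Suppose that the point is in an initial state at time $t$, in a block $Z\in\cZ_k$. Consider the chain of three blocks given by the environment of $Z$. In this chain, the point does not reach a free end up to the time $t'$ of the outcome. Otherwise it would have gone from the linked end of a neighbour to its free end, and at its last visit to the linked end it would have been in a departure state, at a time earlier than $t'$. So its motion in $Y$ up to time $t'$ is the same as in the chain of three blocks. The summary gives its block and its state at time $t'$.

If $t'=n$, we have found the image of the point. If not, it is in a departure state. The next letter is then not in $V$, since $V$ fixes the ends of $B_k[\alpha,\tau]$. The point therefore moves as in $B_k[\alpha,\tau]$ until the corresponding arrival, which is recorded in the summary. This is an initial state at a strictly later time, and we repeat the procedure.

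Hence two words of length $n$ with the same summary have the same image in $\Delta_\omega$, for every $\omega\in\Omega\cap[\alpha]$.

\medskip
\textbf{Step 3: counting summaries.} We have $\vert B_k\vert=10\cdot12^k$, and there are $14^3\cdot3^2$ environments. By Lemma \ref{rare}, a summary has at most $C_1\big((2/3)^kn+12^k\big)$ records. Each record belongs to a fixed set of cardinality at most $C_2(12^kn)^2$.

Now take $k=\lfloor\log_{18}n\rfloor$. Then $(2/3)^kn\leq18\cdot12^k$ and $12^k\leq n^\beta$. So, for each $\alpha\in D^k$, the words of length $n$ have at most $\exp(C_3n^\beta\log n)$ different summaries.

Every element of $\Delta_K$ of length at most $n$ is represented by a word of length exactly $n$, since the identity is a letter. By Step 2, this element is determined by the summaries of the word for the $p_K(k)$ prefixes $\alpha$ that occur in $K$. Therefore
\[\log\gamma_K(n)\leq C_3\,p_K(k)\,n^\beta\log n,\]
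as required.
\end{proof}

\end{document}
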